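\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\title{A nearly linear bound on the Lubell mass of families with a forbidden induced poset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
We prove that a family of sets with no induced copy of a poset $P$ has Lubell mass $O(|P|\log^7|P|)$. This is best possible up to the logarithmic factor; the bound in M\'eroueh's theorem is at least exponential in $|P|$. We also prove the bound $O(hm)$ for posets of height $h$ which embed in the $m$-dimensional hypercube, and show that it is sharp up to a constant factor when $h\leq m/\log\log m$. For the hypercube itself, the largest Lubell mass is $O(m^2)$ and $\Omega(m^2/\log\log m)$.
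\end{abstract}

\section{Introduction}

Let $\p[n]$ be the set of subsets of $[n]=\{1,\ldots,n\}$. Ordered by inclusion it becomes a poset, the \emph{hypercube} $Q_n$. A family $\f\subseteq\p[n]$ contains an \emph{induced copy} of a finite poset $P$ if there is a map $\phi:P\longrightarrow\f$ such that $\phi(x)\subseteq\phi(y)$ exactly when $x\leq y$. Otherwise we call $\f$ \emph{$P$-free}. The \emph{height} of $P$ is the number of elements in a longest chain of $P$, and the \emph{$2$-dimension} of $P$ is the least $m$ for which $Q_m$ contains an induced copy of $P$. The map $x\mapsto\{y:y\leq x\}$ shows that the $2$-dimension is at most $|P|$.

How large can a $P$-free family be? Write $ex^*(n,P)$ for the largest size of a $P$-free subfamily of $\p[n]$. When $P$ is a chain this number was determined by Sperner \cite{sperner} and Erd\H{o}s \cite{erdos}, and it is $(|P|-1+o(1))\binom{n}{\lfloor n/2\rfloor}$. Methuku and P\'alv\"olgyi \cite{methukupav} proved that $ex^*(n,P)/\binom{n}{\lfloor n/2\rfloor}$ is bounded for every fixed $P$, by a constant which is typically exponential in $|P|$. Tomon obtained a polynomial bound when the height is fixed.

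\begin{theorem}[Tomon \cite{tomon}]
\label{tomonthm}
For every $h$ there is a constant $c_h=2^{O(h\log h)}$ such that $ex^*(n,P)\leq|P|^{c_h}\binom{n}{\lfloor n/2\rfloor}$ whenever $P$ has height $h$ and $n$ is sufficiently large.
\end{theorem}

In the same paper he points out that it is not known whether the constant of Methuku and P\'alv\"olgyi can be taken to be linear in $|P|$.

A more sensitive measure of size, which goes back to Lubell's proof \cite{lubell} of Sperner's theorem, is the \emph{Lubell mass}
$$l(\f)=\sum_{F\in\f}1\Big/\binom{n}{|F|}.$$
It is the average number of members of $\f$ on a maximal chain of $\p[n]$. Following Lu and Milans \cite{lumilans}, let $\Lambda^*(P)$ be the supremum of $l(\f)$ over all $n$ and all $P$-free families $\f\subseteq\p[n]$. Then
\begin{equation}
\label{sizemass}
ex^*(n,P)\leq\Lambda^*(P)\binom{n}{\lfloor n/2\rfloor}\qquad\text{for all }n.
\end{equation}
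Lu and Milans proved that $\Lambda^*(P)\leq4|P|+O(\sqrt{|P|})$ for posets of height at most $2$. They conjectured the following theorem.

\begin{theorem}[M\'eroueh \cite{meroueh}]
\label{merouehthm}
$\Lambda^*(P)$ is finite for every poset $P$.
\end{theorem}

The bound given by M\'eroueh's proof grows at least exponentially with $|P|$, whereas a chain has $\Lambda^*(P)=|P|-1$. Our main result is that no poset behaves much worse than a chain. All logarithms are natural unless a base is shown, and all implied constants are absolute.

\begin{theorem}
\label{maintheorem}
Let $P$ be a poset with at least three elements and with $2$-dimension $m$. Then $\Lambda^*(P)=O(m\log^5m\log^2|P|)$. In particular,
$$\Lambda^*(P)=O(|P|\log^7|P|).$$
\end{theorem}

When the height is small, a different argument removes the logarithms.

\begin{theorem}
\label{heighttheorem}
Let $P$ be a poset of height $h$ and $2$-dimension $m\geq1$. Then $\Lambda^*(P)\leq4032\,hm$.
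\end{theorem}

By \eqref{sizemass}, the factor $|P|^{c_h}$ in Theorem \ref{tomonthm} may therefore be replaced by $O(|P|\min\{h,\log^7|P|\})$. This answers the question of linearity for posets of bounded height, and up to a polylogarithmic factor for all posets.

Theorem \ref{heighttheorem} also gives $\Lambda^*(Q_m)=O(m^2)$. Since $l(\p[n])=n+1$, it follows that every $k$-colouring of a hypercube of a suitable dimension $O(km^2)$ has a monochromatic induced copy of $Q_m$. For two colours the quadratic bound is due to Axenovich and Walzer \cite{axwal}. Gajdzica, Hodor and Micek \cite{ghm} recently proved that dimension $\Omega((m/\log m)^{3/2})$ is needed for two colours, which implies that $\Lambda^*(Q_m)=\Omega((m/\log m)^{3/2})$. We show that for the Lubell mass the correct exponent is $2$. Let $Q_{m,s}$ be the poset of those subsets of $[m]$ whose size is $1$, $m-1$ or a multiple of $s$, so that $Q_{m,1}=Q_m$.

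\begin{theorem}
\label{lowertheorem}
If $m$ is sufficiently large and $1\leq s\leq m/8$, then
$$\Lambda^*(Q_{m,s})=\Omega\left(\frac{m^2}{s+\log\log m}\right).$$
In particular, $\Lambda^*(Q_m)=\Omega(m^2/\log\log m)$.
\end{theorem}

The height of $Q_{m,s}$ is at most $m/s+3$, so $\Lambda^*(Q_{m,s})=\Theta(m^2/s)$ for $\log\log m\leq s\leq m/8$. Moreover the sets of size $1$ and $m-1$ alone form a poset of height $2$ with $\Lambda^*\geq m-2$ \cite{lumilans}. Thus Theorem \ref{heighttheorem} is sharp up to a constant factor for $2\leq h\leq m/\log\log m$. Two gaps remain. We do not know whether $\Lambda^*(P)=O(|P|)$ for all $P$, nor whether the factor $\log\log m$ can be removed from the lower bound for $Q_m$.

Here is the plan of the paper. Section \ref{walks} replaces maximal chains by a random walk. In Section \ref{shattered} we use shattered sets to prove Theorem \ref{heighttheorem}. Section \ref{attempt} describes a greedy embedding and explains what stands in the way of analysing it. The tool which overcomes this, Lemma \ref{smoothing}, is proved in Section \ref{smoothsection}, and Theorem \ref{maintheorem} follows in Section \ref{mainproof}. Section \ref{construction} contains the construction for Theorem \ref{lowertheorem}.

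\section{Random walks}
\label{walks}

We write $X^{(r)}$ for the set of $r$-subsets of $X$, and $x_+$ for $\max\{x,0\}$. We always assume $n\geq1$. Random elements of $[n]$ are always chosen uniformly and independently, so repetitions may occur.

Call $\f\subseteq\p[n]$ \emph{low} if all its members have size at most $n/2$. Taking complements preserves the Lubell mass and turns copies of $P$ into copies of its dual, which has the same size, height and $2$-dimension. At the cost of a factor $2$, it is therefore enough to prove our upper bounds for low families.

The \emph{walk from $A\subseteq[n]$} is the sequence $C_t=A\cup\{z_1,\ldots,z_t\}$, $t\geq0$, where $z_1,z_2,\ldots$ are random elements of $[n]$. Its transition operator acts on real functions on $\p[n]$ by
$$Tu(A)=\frac1n\sum_{x\in[n]}u(A\cup\{x\}).$$
For a low family $\f$ with indicator function $f$, let
$$g_\f=\sum_{t\geq0}T^tf.$$
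Thus $g_\f(A)$ is the expected number of times $t$ at which the walk from $A$ lies in $\f$. It is finite, since the walk is absorbed at $[n]\notin\f$, and it vanishes if $|A|>n/2$. We have
\begin{equation}
\label{basic}
g_\f(\emptyset)\geq l(\f)\qquad\text{and}\qquad T^rg_\f\geq g_\f-r.
\end{equation}
The first inequality holds because the distinct sets visited by the walk from $\emptyset$ form a uniformly random maximal chain. The second holds because each of the first $r$ terms of the series is at most $1$.

\section{Shattered sets}
\label{shattered}

A family $\h$ \emph{shatters} a set $I$ if every subset of $I$ has the form $H\cap I$ with $H\in\h$. Lu and Milans \cite{lumilans} used the fact that a family of large Lubell mass shatters some $r$-set. We need it to shatter most $r$-sets. This follows from a biased version of Pajor's form \cite{pajor} of the Sauer--Shelah lemma.

\begin{lemma}
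\label{pajorlemma}
Let $1\leq r\leq t$. If $\h\subseteq\p[t]$ shatters at most three quarters of the sets in $[t]^{(r)}$, then $l(\h)\leq8r$.
\end{lemma}

\begin{proof}
Let $\D$ be the family of sets shattered by $\h$, and let $\mu_p$ be the law of a set containing each element independently with probability $p$. We first show, by induction on $t\geq0$ and for arbitrary $\h$, that $\mu_p(\h)\leq\mu_p(\D)$ when $p\leq1/2$. This is clear for $t=0$. For $t\geq1$ let $\h_0=\{H\in\h:t\notin H\}$ and $\h_1=\{H\setminus\{t\}:t\in H\in\h\}$, and let $\D_0,\D_1\subseteq\p[t-1]$ be the families which they shatter. Then $\D$ contains $\D_0\cup\D_1$, and it contains $I\cup\{t\}$ for each $I\in\D_0\cap\D_1$. As $1-p\geq p$,
\begin{align*}
\mu_p(\D)&\geq(1-p)\mu_p(\D_0\cup\D_1)+p\mu_p(\D_0\cap\D_1)\\
&\geq(1-p)\mu_p(\D_0)+p\mu_p(\D_1)\geq\mu_p(\h).
\end{align*}
The complements of the members of $\h$ shatter the same sets as $\h$ does, so also $\mu_{1-p}(\h)\leq\mu_p(\D)$. Since $l(\h)=(t+1)\int_0^1\mu_p(\h)\,dp$, we obtain $l(\h)\leq2l(\D)$.

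To generate a uniformly random $j$-set, we may take the union of $\lfloor j/r\rfloor$ independent uniformly random $r$-sets and then add random new elements. As $\D$ is closed under taking subsets, the result lies in $\D$ with probability at most $(3/4)^{\lfloor j/r\rfloor}$. Summing over $j$ gives $l(\D)\leq4r$.
\end{proof}

Say that $C$ \emph{supports} $X$ in $\f$ if for every $S\subseteq X$ there is $F\in\f$ with $S\subseteq F\subseteq S\cup C$. This property survives enlarging $C$ and shrinking $X$.

\begin{lemma}
\label{support}
Let $\f$ be low and let $r\geq1$. Let $\sigma(C)$ be the probability that $C$ supports, in $\f$, the set formed by $r$ random elements of $[n]$. If $\G=\{F\in\f:\sigma(F)\leq1/2\}$, then $g_\G(A)\leq36r$ for every $A$.
\end{lemma}

\begin{proof}
Choose $A$ so that $L=g_\G(A)$ is as large as possible. Take random elements $z_1,z_2,\ldots$ and put $X=\{z_1,\ldots,z_r\}$ and $C_t=A\cup\{z_{r+1},\ldots,z_{r+t}\}$. Call $t\geq0$ a \emph{visit} if $X\cup C_t\in\G$. By \eqref{basic}, the expected number of visits is at least $L-r$. Let $\tau\leq\infty$ be the first time at which $C_\tau$ supports $X$ in $\f$.

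Since $\sigma$ is increasing, a visit $t\geq\tau$ can occur only if $\tau<\infty$ and $\sigma(C_\tau)\leq1/2$. In that event $X$ is supported by the largest set $C_t$ with $\sigma(C_t)\leq1/2$. The walk $(C_t)$ is independent of $X$, so the event has probability at most $1/2$. By the strong Markov property and the choice of $A$, the expected number of visits $t\geq\tau$ is at most $L/2$.

To count the earlier visits, let
$$\h_j=\{I\subseteq[j]:A\cup\{z_i:i\in I\}\in\G\}.$$
If $t<\tau$ is a visit and $j=r+t$, then $[j]\in\h_j$ and $\h_j$ does not shatter $[r]$. Call $j\geq r$ \emph{bad} if $[j]\in\h_j$ and $\h_j$ shatters at most three quarters of $[j]^{(r)}$. By the symmetry between $z_1,\ldots,z_j$, the expected number of visits $t<\tau$ for which $r+t$ is not bad is at most $\frac14\sum_j\pr([j]\in\h_j)=L/4$.

Almost surely there are finitely many bad indices. Condition on $j$ being the last of them, and on the multiset $\{z_1,\ldots,z_j\}$. Permuting $z_1,\ldots,z_j$ does not affect whether an index $j'\geq j$ is bad, so their order remains uniformly random. The conditional expectation of the number of $i\leq j$ with $[i]\in\h_j$ is therefore $l(\h_j)$, which is at most $8r$ by Lemma \ref{pajorlemma}. (This way of conditioning on a last visit comes from \cite{lumilans}.) Hence the expected number of bad indices is at most $8r$.

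Altogether $L-r\leq L/2+L/4+8r$, that is, $L\leq36r$.
\end{proof}

We shall embed the levels of $P$ in successive intervals, as in the Ramsey argument of Axenovich and Walzer \cite{axwal}. To find one set $X$ which suits all the intervals we use Harris's inequality \cite{harris}: decreasing events are positively correlated under a product measure on $\p[n]$.

\begin{proof}[Proof of Theorem \ref{heighttheorem}]
Let $r=56m$, and let $\f$ be a low family with $l(\f)>36rh=2016hm$. We must find an induced copy of $P$ in $\f$. Note that $n\geq r$ and $h\leq m+1\leq2m$.

We construct $\emptyset=A_0\subseteq A_1\subseteq\cdots\subseteq A_h$ with $g_\f(A_i)>36r(h-i)$. Given $A_{i-1}$, let $\f_i=\{F\in\f:F\supseteq A_{i-1}\}$, and let $\sigma_i$ be the function which Lemma \ref{support} associates with $\f_i$. By that lemma, the walk from $A_{i-1}$ spends an expected time of at most $36r$ in $\f$ before it reaches a set with $\sigma_i>1/2$. By the strong Markov property there is $A_i\supseteq A_{i-1}$ with $\sigma_i(A_i)>1/2$ and $g_\f(A_i)>36r(h-i)$. At the end $g_\f(A_h)>0$, so $|A_h|\leq n/2$.

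Let $X$ be the set formed by a Poisson number of random elements, with mean $r/2$. Then $X$ contains each element of $[n]$ independently with probability $p=1-e^{-r/(2n)}\geq r/(4n)$. At most $r$ elements are drawn with probability at least $1/2$, so $A_i$ supports $X$ in $\f_i$ with probability at least $1/4$. These $h$ events are decreasing, so they hold simultaneously with probability at least $4^{-h}\geq16^{-m}$. On the other hand,
$$\pr(|X\setminus A_h|<m)\leq2^m\,\e\,2^{-|X\setminus A_h|}\leq2^m(1-p/2)^{n/2}\leq2^me^{-r/16}<16^{-m}.$$
Hence there is an $m$-set $Y$, disjoint from $A_h$, which is supported by $A_i$ in $\f_i$ for every $i$.

Let $x\mapsto S_x$ be an induced copy of $P$ among the subsets of $Y$. If the longest chain of $P$ with top element $x$ has $i$ elements, choose $\phi(x)\in\f$ with
$$S_x\cup A_{i-1}\subseteq\phi(x)\subseteq S_x\cup A_i.$$
Then $x<y$ implies $\phi(x)\subseteq\phi(y)$. Conversely $\phi(x)\cap Y=S_x$, so $\phi(x)\subseteq\phi(y)$ implies $x\leq y$.
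\end{proof}

\section{A greedy embedding}
\label{attempt}

The proof above pays for all $m$ coordinates on every level of $P$. For Theorem \ref{maintheorem} we want to pay for each coordinate essentially once. The following notation is kept until the end of Section \ref{mainproof}.

Let $\f$ be a low family with indicator function $f$, let $g=g_\f$, and let $L$ be the maximum of $g$. Thus $L\geq l(\f)$. Let $(C_t)$ be the walk, with steps $z_1,z_2,\ldots$, from a set $C_0$ with $g(C_0)=L$. Let $\s\subseteq\p[m]$ be a nonempty family, which will play the role of $P$. Choose random elements $x_1,\ldots,x_m$ of $[n]$, independently of the walk, and write $X_S=\{x_i:i\in S\}$.

Fix a positive integer $t^*$. A \emph{path} is a sequence $S_0\subseteq S_1\subseteq\cdots\subseteq S_{t^*-1}$ of members of $\s$, with repetitions allowed. For a function $u$ on $\p[n]$, define the random variable
$$M(u)=\min_{\text{paths}}\ \sum_{t<t^*}u(X_{S_t}\cup C_t).$$
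The next lemma is a greedy argument of a kind used for poset Ramsey numbers, for instance by Gr\'osz, Methuku and Tompkins \cite{gmt}.

\begin{lemma}
\label{greedy}
If $M(f)>0$, then there are times $t(S)$, $S\in\s$, such that $X_S\cup C_{t(S)}\in\f$, and $t(S')\leq t(S)$ whenever $S'\subseteq S$.
\end{lemma}

\begin{proof}
Consider the members of $\s$ in order of size. Given $S$, let $t_0$ be the largest $t(S')$ with $S'\in\s$ and $S'\subsetneq S$, or $0$ if there is no such $S'$. Let $t(S)$ be the least $t\geq t_0$ such that $t=t^*$ or $X_S\cup C_t\in\f$.

For each $S$ there is a sequence $S_0\subseteq\cdots\subseteq S_{t(S)-1}\subseteq S$ in $\s$ with $X_{S_t}\cup C_t\notin\f$ for all $t<t(S)$. Indeed, take the sequence belonging to a set $S'$ which attains $t_0$ (or the empty sequence), and append $t(S)-t_0$ copies of $S$. If $t(S)=t^*$, this is a path showing that $M(f)=0$. Hence $t(S)<t^*$ for every $S$.
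\end{proof}

Any one path meets $\f$ many times on average. However, there are very many paths, and the number of meetings need not be concentrated, so a union bound is of no use. Instead we shall construct smoothed versions $f=u_1,u_2,u_4,\ldots$ of $f$, where $u_k$ hardly changes when somewhat fewer than $k$ random elements are added to its argument. For $k$ somewhat larger than $m$ the choice of path is then irrelevant, and $\e M(u_k)$ is close to $L$. To compare $M(u_k)$ with $M(u_{2k})$, we cut each path into pieces along which it gains few elements. Smoothness will allow us to treat all such pieces at once.

\section{Smoothing}
\label{smoothsection}

We need a form of smoothness which records the elements responsible for a change. Let $D\subseteq[m]$, let $\T$ be a family of subsets of $D$, and let $(Y_S)_{S\in\T}$ be random variables. A \emph{cover} of $(Y_S)$ is a collection $(W_G)_{G\subseteq D}$, where $W_G$ is a nonnegative function of $(x_i)_{i\in G}$ alone, such that always
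$$Y_S\leq\sum_{G\subseteq S}W_G\qquad\text{for all }S\in\T.$$
Its \emph{cost} is $\sum_{G\subseteq D}\e W_G$. In particular $W_\emptyset$ is a constant.

Our covers come from the standard technique of symmetrization, together with Bonami's hypercontractive inequality \cite{bonami}; see \cite[Chapters 8--10]{odonnell}. The inequality says that for independent uniform signs $\xi_i$, real numbers $b_G$ and $q\geq2$,
\begin{equation}
\label{hyper}
\e\Big|\sum_Gb_G\prod_{i\in G}\xi_i\Big|^q\leq\Big(\sum_G(q-1)^{|G|}b_G^2\Big)^{q/2}.
\end{equation}

\begin{lemma}
\label{polynomial}
Let $q\geq2$, $|D|=d$, $|\T|\leq2^q$ and $K\geq\max\{1,2qd\}$. Let $H$ be a symmetric real function of $K$ random elements of $[n]$. For $S\subseteq D$, let $\e H+U_S$ be the mean of $H$ when $|S|$ of its arguments are fixed to be $x_i$, $i\in S$. Then $(U_S^2)_{S\in\T}$ has a cover of cost at most $(16qd/K)\,\e H^2$.
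\end{lemma}

\begin{proof}
The Hoeffding decomposition of $H$ has the form
$$H(y_1,\ldots,y_K)=\e H+\sum_{\emptyset\neq G\subseteq[K]}H_{|G|}(y_G),$$
where $y_G=(y_i)_{i\in G}$, and each $H_i$ is symmetric and has mean zero in each variable. The terms are orthogonal, so $\sum_i\binom Ki\e H_i^2\leq\e H^2$. Also $U_S=\sum_{\emptyset\neq G\subseteq S}H_{|G|}(x_G)$.

Take independent copies $x_i'$ of the $x_i$. Put $\Delta_\emptyset=0$, and for nonempty $G\subseteq D$ put
$$\Delta_G=\sum_{I\subseteq G}(-1)^{|I|}H_{|G|}(x_{G\setminus I},x'_I).$$
Then $\e(\Delta_G\mid x)=H_{|G|}(x_G)$, and $\e\Delta_G^2=2^{|G|}\e H_{|G|}^2$ by orthogonality. The variable $V_G=q^{|G|}\e(\Delta_G^2\mid x)$ depends only on $x_G$. Since $\binom di\leq(d/K)^i\binom Ki$,
$$\nu:=\sum_{G\subseteq D}\e V_G=\sum_{i\geq1}\binom di(2q)^i\,\e H_i^2\leq\frac{2qd}{K}\,\e H^2.$$

Fix $S$, and let $U=\sum_{G\subseteq S}\Delta_G$ and $V=\sum_{G\subseteq S}q^{|G|}\Delta_G^2$. Exchange $x_i$ and $x_i'$ for those $i$ with $\xi_i=-1$. This preserves the law of $(x,x')$ and multiplies $\Delta_G$ by $\prod_{i\in G}\xi_i$, so it leaves $V$ unchanged. If $V=0$ then $U=0$, and otherwise $(U^2-4V)_+\leq|U|^q(4V)^{1-q/2}$. Averaging over $\xi$ first and using \eqref{hyper}, we find that
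$$\e(U^2-4V)_+\leq2^{2-q}\,\e V\leq2^{2-q}\nu.$$
The function $(U,V)\mapsto(U^2-4V)_+$ is convex. By Jensen's inequality conditional on $x$, the variable
$$R_S=\Big(U_S^2-4\sum_{G\subseteq S}V_G\Big)_+$$
also has mean at most $2^{2-q}\nu$. It depends only on $x_S$. Now let $W_G=4V_G+R_G$ for $G\in\T$, and $W_G=4V_G$ for all other $G$. This is a cover of cost at most $8\nu$.
\end{proof}

Call $u:\p[n]\longrightarrow[0,1]$ a \emph{$k$-shift} if $u=f+T\psi-\psi$ for some function $\psi$ with $0\leq\psi\leq4k$ and $\psi([n])=0$. The $k$-shifts form a compact convex set. Since $T^t\psi\to0$, every $k$-shift satisfies
\begin{equation}
\label{shiftmass}
g-4k\leq\sum_{t\geq0}T^tu\leq g\leq L.
\end{equation}

The obvious way to smooth $f$ is to average $T^sf$ over $k\leq s<2k$. This gives small additive errors, but if $\f$ is sparse these errors may be far larger than the function itself. We therefore keep only the part of the average which lies above a threshold, and smooth the rest for longer.

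\begin{lemma}
\label{smoothing}
For every integer $k\geq1$ there are $k$-shifts $u_k$ and $\bar u_k$, with $u_1=f$, which have the following property. Let $0<\delta\leq1/16$, $q\geq2$, $|D|\leq\delta^2k/q$ and $|\T|\leq2^q$. Then for every $A\subseteq[n]$ the variables
$$|u_k(A\cup X_S)-u_k(A)|,\qquad S\in\T,$$
have a cover of cost at most $200\,\delta\,\bar u_k(A)$.
\end{lemma}

\begin{proof}
If $k=1$ then $D$ must be empty, and we take $u_1=\bar u_1=f$. Let $k\geq2$. Put $f_0=f$, and for $j\geq0$ put
$$K_j=2^jk,\qquad v_j=\frac1{K_j}\sum_{s=K_j}^{2K_j-1}T^sf_j,\qquad f_{j+1}=\min\{v_j,4^{-j-1}\}.$$
Both $f_j$ and $v_j$ take values in $[0,4^{-j}]$ and vanish at $[n]$. Moreover $v_j-f_j=T\psi_j-\psi_j$, where
$$0\leq\psi_j=\frac1{K_j}\sum_{s=K_j}^{2K_j-1}\sum_{i<s}T^if_j\leq2^{1-j}k.$$
Let $w_j=v_j-f_{j+1}=(v_j-4^{-j-1})_+$, so that $0\leq w_j\leq4^{-j}-4^{-j-1}$. The function
$$u^{(j)}=v_j+\sum_{i<j}w_i=f+\sum_{i\leq j}(v_i-f_i)$$
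takes values in $[0,1]$ by the first expression, and so it is a $k$-shift by the second. Hence
$$u_k=\lim_{j\to\infty}u^{(j)}=\sum_{j\geq0}w_j\qquad\text{and}\qquad\bar u_k=(1-2^{-1/2})\sum_{j\geq0}2^{-j/2}u^{(j)}$$
are $k$-shifts. Note that $\sum_j2^{-j/2}v_j\leq4\bar u_k$.

Fix $A$ and $j$. Write $K=K_j$, $\alpha=4^{-j}$ and $\delta_j=2^{-j/2}\delta$, so that $q|D|/K\leq\delta_j^2$. Apply Lemma \ref{polynomial} to
$$H(y_1,\ldots,y_K)=\frac1K\sum_{s=0}^{K-1}T^sf_j(A\cup\{y_1,\ldots,y_K\}).$$
As $0\leq H\leq\alpha$ and $\e H=v_j(A)$, we obtain a cover of $(U_S^2)$ of cost at most $16\delta_j^2\alpha v_j(A)$. Here
$$v_j(A)+U_S=\frac1K\sum_{s=K-|S|}^{2K-1-|S|}T^sf_j(A\cup X_S),$$
which differs from $v_j(A\cup X_S)$ by at most $\alpha|S|/K\leq\delta_j\alpha$. We claim that
\begin{equation}
\label{onescale}
|w_j(A\cup X_S)-w_j(A)|\leq16\delta_jv_j(A)+\frac{2U_S^2}{\delta_j\alpha}.
\end{equation}
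The left side is at most $|v_j(A\cup X_S)-v_j(A)|\leq|U_S|+\delta_j\alpha$. If $|U_S|\geq\delta_j\alpha$, this is bounded by the second term on the right. If $|U_S|<\delta_j\alpha$ and $v_j(A)\geq\alpha/8$, it is bounded by the first. In the remaining case both $v_j(A)$ and $v_j(A\cup X_S)$ are less than $\alpha/4$, so the left side is zero.

By \eqref{onescale}, the changes in $w_j$ have a cover of cost at most $48\delta_jv_j(A)$. Adding these covers over all $j$ gives the required cover, of cost at most $192\,\delta\,\bar u_k(A)$.
\end{proof}

\section{Proof of Theorem \ref{maintheorem}}
\label{mainproof}

Lemma \ref{onestep} below compares two consecutive scales, and Lemma \ref{allsteps} adds up the comparisons. After that it remains only to make the greedy copy an induced one.

\begin{lemma}
\label{onestep}
Let $0<\delta\leq10^{-4}$, $q\geq2$, $|\s|\leq N\leq2^q$ and $1\leq k\leq mq/\delta^2$. Then
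$$\e M(u_{2k})\leq\e M(u_k)+1205\,\delta L+16mq\delta^{-3}\log(1+N^2L).$$
\end{lemma}

\begin{proof}
Write $u=u_k$ and $u'=u_{2k}$. Let $d=\lfloor\delta^2k/q\rfloor$ and $\beta=\delta/(8k)$, and define the functions
$$a=(1-1203\delta)u'-u,\qquad\kappa=200\delta(\bar u_k+\bar u_{2k}).$$
Thus $a\leq u'$ and $|a|\leq\min\{1,u+u'\}$.

We first find a function $\varphi$ with $|\varphi-1|\leq\delta$ and
\begin{equation}
\label{potential}
(1+\beta a)\,T\varphi+\beta\delta u'+3\beta\kappa\leq\varphi.
\end{equation}
Consider
\begin{align*}
b&=a+\delta(u+u')+\delta u'+3\kappa\\
&=(1-1201\delta)u'+600\delta(\bar u_k+\bar u_{2k})-(1-\delta)u.
\end{align*}
This is $1-\delta$ times a difference of two $2k$-shifts, so $b=T\chi-\chi$ for some $\chi$ with $|\chi|\leq8k$. Let $\varphi=1-\beta\chi$. Then $T\varphi=\varphi-\beta b$ and $a\,T\varphi\leq a+\delta(u+u')$, which gives \eqref{potential}.

A \emph{run} is a nondecreasing sequence $(S_t)_{t\in I}$ of members of $\s$, indexed by an interval $I\subseteq\{0,\ldots,t^*-1\}$. Its \emph{value} is
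$$\prod_{t\in I}\bigl(1+\beta a(X_{S_t}\cup C_t)\bigr).$$
Let $R\in\s$, and let $G\subseteq R$ satisfy $|R\setminus G|\leq d$; we do not require $G\in\s$. For $0\leq t\leq t^*$, let $1+Y^R_t(G)$ be the largest value of a run which starts at time $t$ and whose terms all lie between $G$ and $R$. The empty run, of value $1$, is allowed. So $Y_t^R(G)$ is nonnegative, and it does not increase when $G$ is enlarged.

\begin{claim}
\label{backward}
$\e\bigl(Y^R_t(G)\mid(x_i)_{i\in G},z_1,\ldots,z_t\bigr)\leq\varphi(X_G\cup C_t)/\delta$.
\end{claim}

\begin{proof}
We omit the superscript $R$ and use downward induction on $t$, for all $G$ at once. We have $Y_{t^*}(G)=0$, so let $t<t^*$. The conditioning determines $A=X_G\cup C_t$, and it leaves $z_{t+1}$ and $(x_i)_{i\in R\setminus G}$ independent and uniform. Apply Lemma \ref{smoothing} to both $u$ and $u'$, with $D=R\setminus G$ and $\T=\{S\setminus G:S\in\s,\ G\subseteq S\subseteq R\}$. Adding the two covers gives nonnegative variables $W_{G'}$, each depending only on $A$ and $(x_i)_{i\in G'}$. Their conditional means sum to at most $\kappa(A)$, and
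$$a(X_S\cup C_t)\leq a(A)+\sum_{G'\subseteq S\setminus G}W_{G'}$$
for all $S\in\s$ with $G\subseteq S\subseteq R$.

If an optimal run begins with $S$, then
$$1+Y_t(G)\leq\bigl(1+\beta a(X_S\cup C_t)\bigr)\bigl(1+Y_{t+1}(S)\bigr).$$
Now $Y_{t+1}(S)\leq Y_{t+1}(G\cup G')$ for every $G'\subseteq S\setminus G$. Therefore
$$Y_t(G)\leq\beta u'(A)+(1+\beta a(A))Y_{t+1}(G)+\beta\sum_{G'\subseteq R\setminus G}W_{G'}\bigl(1+Y_{t+1}(G\cup G')\bigr).$$
This inequality no longer involves $S$, and it also holds if the optimal run is empty.

By induction, $Y_{t+1}(G)$ has conditional mean at most $T\varphi(A)/\delta$. For a term of the last sum, condition further on $(x_i)_{i\in G'}$ and $z_{t+1}$. This determines $W_{G'}$, and by induction the other factor then has mean at most $1+(1+\delta)/\delta\leq3/\delta$. So the conditional mean of $Y_t(G)$ is at most
$$\beta u'(A)+(1+\beta a(A))\,T\varphi(A)/\delta+3\beta\kappa(A)/\delta,$$
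and \eqref{potential} completes the induction.
\end{proof}

Call a nonempty run \emph{short} if its last term has at most $d$ more elements than its first. Let $Z$ be the maximum of $1$ and the values of all short runs. For any numbers $b_t$,
$$\prod_{t\in I}(1+b_t)=1+\sum_{t\in I}b_t\prod_{s\in I,\,s>t}(1+b_s).$$
Applying this to a short run with last term $R$, we see that
$$Z\leq1+\sum_{S,R}\ \sum_{t<t^*}\beta u'(X_S\cup C_t)\bigl(1+Y^R_{t+1}(S)\bigr),$$
where the outer sum is over $S,R\in\s$ with $S\subseteq R$ and $|R\setminus S|\leq d$. By Claim \ref{backward} and \eqref{shiftmass},
$$\e Z\leq1+N^2\beta L\cdot3/\delta\leq1+N^2L.$$

We have $\log(1+\beta a)\geq\beta a-\beta^2a^2\geq\beta(a-\delta(u+u'))$. So every short run satisfies
$$\sum_{t\in I}\bigl((1-1204\delta)u'-(1+\delta)u\bigr)(X_{S_t}\cup C_t)\leq\beta^{-1}\log Z.$$
Take a path attaining $M(u)$ and cut it according to the value of $\lfloor|S_t|/(d+1)\rfloor$. This produces at most $m/(d+1)+1\leq2mq/(\delta^2k)$ short runs. Hence
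$$(1-1204\delta)M(u')\leq(1+\delta)M(u)+16mq\delta^{-3}\log Z.$$
By \eqref{shiftmass} applied to a constant path, $\e M(u)$ and $\e M(u')$ are at most $L$. The lemma follows on taking expectations, since $\e\log Z\leq\log\e Z$.
\end{proof}

\begin{lemma}
\label{allsteps}
There is an absolute constant $c$ with the following property. Suppose that $2\leq m\leq N\leq2^m$, $|\s|\leq N$ and $L\geq cm\log^4m\log^2N$. If $t^*$ is sufficiently large, then $\pr(M(f)>0)\geq1/8$.
\end{lemma}

\begin{proof}
Let $q=\lceil\log_2N\rceil+1\leq m+1$ and $\delta=\gamma/\log m$. Let $K=2^J$ be the least power of two with $K\geq mq/\delta^2$. Then $J=O(\log m+\log(1/\gamma))$, so we may fix the absolute constant $\gamma>0$ in such a way that $(J+1)\delta\leq10^{-4}$.

For $k=K$, Lemma \ref{smoothing} applies with $D=[m]$, $\T=\s$ and $A=C_t$. Together with \eqref{shiftmass} it shows that, for large $t^*$,
$$\e M(u_K)\geq\sum_{t<t^*}\e\bigl(u_K(C_t)-200\delta\bar u_K(C_t)\bigr)\geq L-4K-1-200\delta L.$$
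Applying Lemma \ref{onestep} for $k=1,2,4,\ldots,K/2$ now gives
\begin{align*}
\e M(f)&\geq L-1205(J+1)\delta L-4K-1-16Jmq\delta^{-3}\log(1+N^2L)\\
&\geq\tfrac78L-O\bigl(m\log^4m\,\log N\,\log(NL)\bigr).
\end{align*}
The ratio $\log(NL)/L$ decreases in $L$ in our range, and at $L=cm\log^4m\log^2N$ we have $\log(NL)=O(\log N+\log c)$. So $\e M(f)\geq L/2$ if $c$ is large enough.

Fix $S\in\s$, and let $V=\sum_{t\geq0}f(X_S\cup C_t)$. Then $M(f)\leq V$, and by the Markov property
$$\e V^2\leq2\sum_{t\geq0}\e\bigl(f(X_S\cup C_t)g(X_S\cup C_t)\bigr)\leq2L^2.$$
The Cauchy--Schwarz inequality gives $(L/2)^2\leq2L^2\,\pr(M(f)>0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Denote the $2$-dimension of $P$ by $m_0$, so that $2\leq m_0\leq|P|\leq2^{m_0}$. Let $b=\lceil4\log(9m_0)\rceil$ and $m=bm_0$, and partition $[m]$ into blocks $B_1,\ldots,B_{m_0}$ of size $b$. Take an induced copy of $P$ in $\p[m_0]$ and replace each element $i$ by the block $B_i$. This gives an induced copy $\s$ of $P$ in $\p[m]$ whose members are unions of blocks. Let $N=\max\{|P|,m\}$.

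Suppose that $\f$ is low and $l(\f)\geq c'm_0\log^5m_0\log^2|P|$, where $c'$ is a sufficiently large absolute constant. Then Lemma \ref{allsteps} applies, and $n\geq l(\f)-1\geq4m$.

Let $C^*$ be the largest set of size at most $n/2$ visited by the walk; it exists because $g(C_0)>0$. For each $i$, the set $C^*\cup X_{[m]\setminus B_i}$ has size at most $3n/4$ and is independent of $(x_j)_{j\in B_i}$. It therefore contains $X_{B_i}$ with probability at most $(3/4)^b\leq1/(9m_0)$. Since $1/9<1/8$, there is an outcome in which $M(f)>0$ and
\begin{equation}
\label{private}
X_{B_i}\not\subseteq C^*\cup X_{[m]\setminus B_i}\qquad\text{for all }i.
\end{equation}

Take the times given by Lemma \ref{greedy} and put $\phi(S)=X_S\cup C_{t(S)}\in\f$. As $\f$ is low, $C_{t(S)}\subseteq C^*$. If $S\subseteq S'$ then $\phi(S)\subseteq\phi(S')$. If $S\not\subseteq S'$, then some block is contained in $S$ and disjoint from $S'$, and \eqref{private} shows that $\phi(S)\not\subseteq\phi(S')$. So $\f$ contains an induced copy of $P$.
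\end{proof}

\section{Families containing no induced hypercube}
\label{construction}

We now prove Theorem \ref{lowertheorem}. We divide $\p[n]$ into bands of consecutive layers, and arrange that a copy of $Q_{m,s}$ can be driven out of any band by adding a few of its coordinates. This is also the strategy of Gajdzica, Hodor and Micek \cite{ghm}, and like them we use a variant of Talagrand's random monotone formulas \cite{talagrand}. Their colouring needs about $\sqrt{m\log m}$ coordinates for each band. Having only one family to look after, we can manage with $O(\log m)$. For most bands we reduce this further to $O(\log\log m)$, by means of a second formula in only $O(\log^3m)$ integer variables.

Order $\Z^d$ coordinatewise. Write $|a|$ for the sum of the coordinates of $a\in\Z^d$, and $\one_I$ for the indicator vector of $I\subseteq[d]$.

\begin{lemma}
\label{upsets}
Let $d,k,t$ be positive integers with $t\leq8k$. There are random up-sets $V_0,V_1,\ldots$ of $\Z^d$ such that, for every $a\in\Z_{\geq0}^d$ and $j=\lfloor|a|/k\rfloor$,
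\begin{enumerate}
\item $\pr(a\in V_j)\leq1/10$;
\item for every $D\subseteq[d]$ with $|D|\geq8k$, the probability that $a+\one_I\notin V_j$ for all $I\in D^{(t)}$ is at most $\exp(-e^t/10)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=1+t/k$. Place at each $z\in\Z^d$ an independent Poisson number of marks, with mean $\frac1{10}(1-1/\lambda)^d\lambda^{|z|-(j+1)k}$. Let $V_j$ be the set of points lying at or above a mark. Summing a geometric series in each coordinate, we find that the expected number of marks at points $z\leq a$ is $\mu=\frac1{10}\lambda^{|a|-(j+1)k}$. Here $e^{-t}/10\leq\mu\leq1/10$, which proves the first statement.

For $I\in D^{(t)}$, consider the points $z\leq a+\one_I$ with $z_i=a_i+1$ for all $i\in I$. The expected number of marks at these points is $\mu(\lambda-1)^t$, and different sets $I$ give disjoint sets of points. The total number of such marks is thus Poisson, with mean
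$$\mu\binom{|D|}{t}\left(\frac tk\right)^t\geq\frac{e^{-t}8^t}{10}\geq\frac{e^t}{10}.$$
This proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowertheorem}]
Let
\begin{gather*}
n=m^6,\qquad k_1=\lfloor m/16\rfloor,\qquad t_1=\lceil7\log m\rceil,\\
k_2=\lceil2\log^3m\rceil,\qquad d=16k_2,\qquad t_2=\lceil5\log\log m\rceil,\\
b=\lceil m/\log^2m\rceil,\qquad w=\left\lfloor\frac{m}{4(s+t_2)}\right\rfloor\geq1.
\end{gather*}
For $i\in[w]$, \emph{band $i$} consists of the sets $A\subseteq[n]$ with $(i-1)m^5\leq|A|<im^5$.

Apply Lemma \ref{upsets} with parameters $n,k_1,t_1$ to obtain up-sets $V_j$ of $\Z^n$, and with parameters $d,k_2,t_2$ to obtain up-sets $V_j'$ of $\Z^d$. Choose also $w$ partial colourings of $[n]$ with colours from $[d]$. In each of them, an element receives any given colour with probability $4/m$ and is otherwise left uncoloured, all choices being independent. Let $a_i(A)\in\Z^d$ list the numbers of elements of $A$ of each colour in the $i$th colouring. Define the nondecreasing functions
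$$\rho(A)=\lfloor|A|/k_1\rfloor,\qquad\rho_i(A)=\lfloor|a_i(A)|/k_2\rfloor.$$
Call $Y\subseteq[n]$ \emph{$i$-poor} if it receives fewer than $d/2=8k_2$ distinct colours in the $i$th colouring. With probability $1-o(1)$ as $m\to\infty$, the following three statements hold.
\begin{enumerate}
\item[(a)] If $A$ and $Y$ are disjoint and $|Y|\geq m/2$, then $\one_{A\cup Z}\in V_{\rho(A)}$ for some $Z\in Y^{(t_1)}$.
\item[(b)] If $A$ and $Y$ are disjoint and $Y$ is not $i$-poor, then $a_i(A\cup Z)\in V'_{\rho_i(A)}$ for some $Z\in Y^{(t_2)}$.
\item[(c)] If $|Y|\geq m/2$, then $Y$ is $i$-poor for fewer than $b$ values of $i$.
\end{enumerate}
Indeed, (a) fails with probability at most $4^n\exp(-m^7/10)$. For (b) it suffices that, for all $a\in\{0,\ldots,n\}^d$ and all $D\subseteq[d]$ with $|D|\geq8k_2$, some $I\in D^{(t_2)}$ has $a+\one_I\in V'_{\lfloor|a|/k_2\rfloor}$. We then let $D$ be the set of colours on $Y$, and let $Z$ contain one element of $Y$ of each colour in $I$. So (b) fails with probability at most $(2n+2)^d\exp(-(\log m)^5/10)$, which is $o(1)$ because $d\log n=O(\log^4m)$. For (c) it suffices to consider sets of size $\lceil m/2\rceil$. Such a set is $i$-poor with probability at most $2^d(1-2d/m)^{m/2}\leq e^{-d/4}$, independently for different $i$. So (c) fails with probability at most $n^m2^we^{-db/4}$, which is $o(1)$ because $db/4\geq8m\log m$.

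Call a set $A$ in band $i$ \emph{admissible} if
$$\one_A\notin V_{\rho(A)},\qquad a_i(A)\notin V'_{\rho_i(A)},\qquad\bigl||a_i(A)|-4d|A|/m\bigr|\leq m^3.$$
By Lemma \ref{upsets} and Chebyshev's inequality, a given set fails to be admissible with probability at most $1/10+1/10+4d/m\leq1/4$. The bands have total Lubell mass $wm^5$. By Markov's inequality, with probability at least $1/2$ the admissible sets have Lubell mass at least $wm^5/2$. Fix an outcome in which this holds together with (a), (b) and (c).

On the admissible sets of band $i$, the function $\rho+\rho_i$ takes at most
$$\frac{m^5}{k_1}+\frac{4dm^4+2m^3}{k_2}+3\leq100m^4$$
values. Split these sets into classes according to this value, and let $\f_i$ be a class of largest Lubell mass. Then $\f=\f_1\cup\cdots\cup\f_w$ satisfies
$$l(\f)\geq\frac{wm}{200}=\Omega\left(\frac{m^2}{s+\log\log m}\right).$$
If $A\subseteq B$ both lie in $\f_i$, then $\rho(A)=\rho(B)$ and $\rho_i(A)=\rho_i(B)$, because both functions are nondecreasing and their sum is constant on $\f_i$. Since $B$ is admissible and the $V_j$ and $V_j'$ are up-sets, this has the following consequence.
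\begin{itemize}
\item[$(*)$] If $A\in\f_i$, and $Z$ is a set given by (a) or by (b) for this $A$ and $i$, then no member of $\f_i$ contains $A\cup Z$.
\end{itemize}

Suppose now that $\phi:Q_{m,s}\longrightarrow\f$ is an induced copy. As in \cite{axwal}, choose $y_e\in\phi(\{e\})\setminus\phi([m]\setminus\{e\})$ for each $e\in[m]$. Then $y_e\in\phi(S)$ if and only if $e\in S$; in particular the $y_e$ are distinct. We shall construct an infinite sequence $\emptyset=S_0\subseteq S_1\subseteq\cdots$, with each $|S_j|$ divisible by $s$ and at most $m/2$, such that $\phi(S_j)\in\f_{i_j}$ and $i_0<i_1<\cdots$. As there are only $w$ bands, this will be a contradiction.

Suppose that $S_0,\ldots,S_j$ have been constructed, so that $j+1\leq w$. The set $Y_j=\{y_e:e\notin S_j\}$ is disjoint from $A=\phi(S_j)$ and has size at least $m/2$. Choose $Z\subseteq Y_j$ by (a) if $Y_j$ is $i_j$-poor, and by (b) with $i=i_j$ otherwise. Form $S_{j+1}$ from $S_j\cup\{e:y_e\in Z\}$ by adding fewer than $s$ further elements of $[m]$, so as to make its size divisible by $s$. There is room for this, since $m/2+t_1+s\leq m$. Then $\phi(S_{j+1})\supseteq A\cup Z$, so $i_{j+1}>i_j$ by $(*)$.

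If (a) was used at a step $j'\leq j$, then $Y_j$ is $i_{j'}$-poor, because $Y_j\subseteq Y_{j'}$. By (c) there are fewer than $b$ such steps. Therefore
$$|S_{j+1}|\leq w(s+t_2)+bt_1\leq m/4+O(m/\log m)\leq m/2,$$
and the construction continues. This contradiction shows that $\f$ is $Q_{m,s}$-free.
\end{proof}

\end{document}
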